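\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\inte}{\operatorname{int}}

\title[On the antimonotonicity of bifurcations]{On the antimonotonicity of bifurcations for interval maps with several critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a generic one-parameter family of smooth interval maps both creates and annihilates periodic orbits infinitely often near every parameter at which a chaotic attractor contains two critical points. The same is true of generic curves of real cubic polynomials. This confirms the antimonotonicity conjecture, which Dawson, Grebogi, Yorke, Kan and Ko\c{c}ak proposed in 1992 on geometric and numerical grounds.
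\end{abstract}

\maketitle

\section{Introduction}\label{intro}
As the parameter of the logistic family increases, periodic orbits are born and none is ever lost \cite{MTh,Tsu}. Dissipative diffeomorphisms of the plane behave very differently. Kan, Ko\c{c}ak and Yorke showed that near a non-degenerate homoclinic tangency periodic orbits are both created and annihilated infinitely often, a phenomenon known as \textit{antimonotonicity} \cite{KKY}. Dawson, Grebogi, Yorke, Kan and Ko\c{c}ak proposed that it already occurs in dimension one once there are two critical points \cite{DGYKK}. In the form given in \cite{DGK}, this \textit{antimonotonicity conjecture} says the following: if at some parameter two critical points lie in a chaotic attractor, then, generically, periodic orbits are created and destroyed infinitely often in every neighborhood of that parameter. The evidence consisted of a geometric mechanism and a numerical study of a cubic family.

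Rigorous work on multimodal families has mostly concerned the entropy. Its level sets are connected for polynomials whose critical points are real \cite{MTr,BvS15}, but this does not determine what happens along a smooth curve; see the discussion of antimonotonicity in \cite{MTr}. Certain curves are known not to be monotone. Bruin and van Strien found some by varying a single critical value of a polynomial \cite[Theorem 1.1]{BvS13}, and Filom and Pilgrim found others among real quadratic rational maps \cite{FP}. These results say nothing about the neighborhood of an arbitrary chaotic parameter, and as far as we know the conjecture has been open even for cubic polynomials. The difficulty is that the critical orbits may be recurrent, so that a local perturbation cannot steer them into the position which the mechanism requires.

We now fix the setting. Let $I=[0,1]$ and $4\leq r\leq\infty$. The letter $\mathcal{X}$ stands for either of two spaces:
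\begin{itemize}
\item the space $\mathcal{A}^r$ of $C^r$ maps $I\to(0,1)$ whose critical points are non-degenerate and lie in $(0,1)$ (the \textit{smooth case});
\item the space $\mathcal{P}$ of real cubic polynomials $f$ with $f(\partial I)=\partial I$ that have two distinct critical points in $(0,1)$ with critical values in $(0,1)$ (the \textit{cubic case}).
\end{itemize}
A \textit{family} is a $C^r$ map $(t,x)\mapsto f_t(x)$ on $[0,1]\times I$ with $f_t\in\mathcal{X}$ for all $t$. Families form a Baire space in the $C^r$ topology. Suppose that $x$ has exact period $n$ and multiplier $1$ under $f_t$. The parameter $t$ is \textit{orbit-creating} if
\begin{equation}\label{fold}
\partial_t f_t^n(x)\cdot\partial_x^2f_t^n(x)
\end{equation}
is negative, and \textit{orbit-annihilating} if it is positive. Thus a pair of cycles appears, respectively disappears, in a non-degenerate saddle-node bifurcation as $t$ increases.

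A \textit{chaotic attractor} of $f$ is a finite union $T\subset(0,1)$ of non-degenerate compact intervals such that:
\begin{enumerate}[(i)]
\item $f(T)=T$ and $f$ is topologically transitive on $T$;
\item $T=\bigcap_n f^n(N)$ for a compact neighborhood $N$ of $T$ with $f(N)\subset\inte N$, and $\partial T$ contains no critical point;
\item every cycle in $T$ has a multiplier of modulus greater than one.
\end{enumerate}

\begin{theorem}\label{main}
In both the smooth and the cubic case there is a residual set of families with the following property. If $t_0\in(0,1)$ and $f_{t_0}$ has a chaotic attractor $T$ containing at least two critical points, then every neighborhood of $t_0$ contains infinitely many orbit-creating and infinitely many orbit-annihilating parameters. The bifurcating cycles can be taken in any prescribed neighborhood of $T$.
\end{theorem}

\noindent
One residual set serves for all $t_0$. Nothing is assumed about the recurrence of the critical points, the growth of derivatives along their orbits, or the sign of the Schwarzian derivative. Some genericity is necessary, since a family of smooth conjugates of a single map does not bifurcate at all.

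The proof has two points of contact with the strategy by which Filom and Pilgrim disconnected level sets of the entropy \cite{FP}. They start from \textit{bitransitive} maps, for which one orbit passes through both critical points. They then continue curves of constant real combinatorics to the edge of the parameter plane, and use these curves as barriers. After recalling the necessary background in \S\ref{background}, we develop loose local analogues of both ingredients in \S\ref{construction}. Near a map with a bitransitive \textit{homoclinic} orbit, bifurcations occur in both directions; this makes the mechanism of \cite{DGYKK,DGK} precise. If, on the other hand, bifurcations near $f_{t_0}$ occur in only one direction, then the curves along which a critical point lands on a given repelling cycle are disjoint Lipschitz graphs that cross a whole rectangle of parameters. These barriers enclose a hypersurface of maps with the combinatorics of $f_{t_0}$. In \S\ref{proof} we contradict this using the fact that the conjugacy class has codimension at least two. That fact is due to Kozlovski, Shen and van Strien \cite{KSS} in the cubic case, and to Clark and van Strien \cite{CvS} in the form needed for the smooth case.

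\section{Background on Chaotic Attractors and Conjugacy Classes of Interval Maps}\label{background}
This section collects the results from one-dimensional dynamics that we use, and attaches to a chaotic attractor a repelling cycle against which the critical orbits will be measured.

\begin{convention}\label{setting}
We write $E$ for the space of directions in $\mathcal{X}$. It is $C^r(I)$ in the smooth case, and the plane of polynomials of degree at most three vanishing on $\partial I$ in the cubic case. The symbol $\|\cdot\|$ denotes the $C^r$ norm if $r<\infty$, and the $C^k$ norm for a suitably large finite $k$ if $r=\infty$. A cycle is \textit{repelling} if its multiplier has modulus greater than one. The notation $[a,b]$ does not presuppose $a\leq b$.
\end{convention}

Because $r\geq4$, near a critical point $c$ a map $f\in\mathcal{X}$ has the form $f(c)\pm\phi^2$ with $\phi$ a $C^3$ diffeomorphism. The following facts therefore apply. In them $Sf=f'''/f'-\frac32(f''/f')^2$ is the Schwarzian derivative, which satisfies $S(f\circ g)=(Sf\circ g)(g')^2+Sg$.
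\begin{enumerate}[\bfseries F1.]
\item (No wandering intervals \cite[Chapters II and IV]{dMvS}.) If all iterates of $f$ are monotone on a non-degenerate interval, then each of its points is asymptotic to a cycle. Consequently, if a compact forward invariant set contains only repelling cycles, every non-degenerate interval in it has an iterate with a critical point in its interior.
\item (Ma\~n\'e's theorem \cite[Chapter III]{dMvS}.) Suppose $N$ is compact, $f(N)\subset\inte N$, and all cycles in $N$ are repelling. For each open neighborhood $U$ of the critical points in $N$ there are $C>0$ and $\lambda>1$ such that $|Df^n(x)|\geq C\lambda^n$ whenever $x,\dots,f^{n-1}(x)\in N-U$. Such an estimate can be checked on a single iterate, so it holds with uniform constants for all maps $C^1$-close to $f$.
\item (Van Strien and Vargas \cite[Theorem C]{vSV}.) A critical point which is not in the basin of a periodic attractor has a neighborhood $U$ such that $Sf^{n+1}(x)<0$ whenever $n\geq0$, $f^n(x)\in U$ and $Df^{n+1}(x)\neq0$.
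\item (Minimum principle \cite[Chapter II]{dMvS}.) If $R'>0$ and $SR<0$ on $[a,b]$, then $R'>\min\{R'(a),R'(b)\}$ in the interior of $[a,b]$.
\end{enumerate}

We also need two theorems on the size of conjugacy classes. The first combines the rigidity theorem of \cite{KSS} with the absence of invariant line fields \cite{Shen}; compare \cite{BvS15}.

\begin{theorem}\label{rigidity}
If two maps in $\mathcal{P}$ have only repelling cycles and are conjugate by an increasing homeomorphism of $I$, then they are equal.
\end{theorem}

For the second, let $\tilde I$ be a compact interval and $\Omega_a$ its complex $a$-neighborhood. Let $\mathcal{B}_a^\nu$ be the space of real analytic self-maps of $\tilde I$ that preserve $\partial\tilde I$, have repelling boundary cycles and $\nu$ non-degenerate interior critical points, and extend continuously to $\overline{\Omega}_a$ and holomorphically to $\Omega_a$ without further critical points. It carries the supremum metric on $\overline{\Omega}_a$. Call a cycle \textit{hyperbolic} if its multiplier is not $0$ or $\pm1$.

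\begin{theorem}[{\cite[Theorem A]{CvS}}]\label{manifold}
Suppose all cycles of $G_0\in\mathcal{B}_a^\nu$ are hyperbolic. The maps in $\mathcal{B}_a^\nu$ that have only hyperbolic cycles, and are conjugate to $G_0$ by an increasing homeomorphism respecting the critical points, form an embedded Banach submanifold of codimension $\nu-\zeta$. Here $\zeta$ is the maximal number of critical points of $G_0$ in basins of periodic attractors with pairwise disjoint infinite orbits.
\end{theorem}

In particular, the codimension is at least the number of critical points outside the basins of periodic attractors.

\begin{proposition}\label{attractor}
Let $T$ be a chaotic attractor of $f\in\mathcal{X}$, and let $V$ be a neighborhood of $T$. There are a neighborhood $N\subset V\cap(0,1)$ of $T$ which is a finite union of compact intervals, a cycle $O\subset T$, and a neighborhood $\mathcal{U}$ of $f$ with the following properties:
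\begin{enumerate}[\bfseries a.]
\item (trapping) the critical points and cycles of $f$ in $N$ lie in $T$; every $g\in\mathcal{U}$ satisfies $g(N)\subset\inte N$, its critical points in $N$ are the continuations of those of $f$, and $O$ continues to a repelling cycle $O_g$;
\item (no landing) no critical point of $f$ in $N$ is eventually mapped to $O$;
\item (separation) every non-degenerate interval in $N$ has an $f$-iterate that contains three points of $O$;
\item (backward orbits) for $g\in\mathcal{U}$, every critical point of $g$ in $N$ has a backward orbit in $N$ that tends to $O_g$.
\end{enumerate}
\end{proposition}

\begin{proof}
An attracting set has arbitrarily small trapping neighborhoods. Take a small one and keep only its components that meet $T$. This gives \textbf{a} for any cycle $O\subset T$, once $\mathcal{U}$ is small.

A transitive piecewise monotone map decomposes into finitely many cyclically permuted intervals $T_i$ with disjoint interiors, and every non-degenerate interval in $T$ has, for each $i$, an iterate containing $T_i$. A point common to two of the $T_i$ is periodic; see \cite[Chapter 2]{Rue} for these facts. Hence each critical point in $T$ is interior to some $T_i$. By \textbf{F1}, every non-degenerate interval in $N$ has an iterate that overlaps $T$, and so it also has, for each $i$, an iterate containing $T_i$.

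There are infinitely many cycles in $T$, and only finitely many of each period because they are repelling. Each critical orbit meets at most one of them. So we may choose $O$ to satisfy \textbf{b} and to have three points in one $T_i$. This gives \textbf{c}.

Let $p\in O$ have period $\ell$. Fix a small interval $J\subset N$ around $p$ such that, for all $g$ near $f$, the inverse branch $h_g$ of $g^\ell$ fixing the continuation of $p$ is a uniform contraction of $J$ into itself. A critical point $c\in N$ is interior to some $f^k(J)$. Its continuation therefore lies in $g^k(J)$ for $g$ near $f$, and iterating $h_g$ gives \textbf{d}.
\end{proof}

\begin{convention}\label{marked}
From now on $f,T,N,O,\mathcal{U}$, as well as $p,\ell,J,h_g$, are as above. We take $\mathcal{U}$ small enough for Lemma \ref{free} below. The \textit{marked points} of $g\in\mathcal{U}$ are the points of $O_g$ and the points $g^n(c)$, where $n\geq0$ and $c\in N$ is critical. They are labeled, and each depends continuously on $g$. We say that $g$ has \textit{the combinatorics of $f$} if every equality and every strict inequality between marked points of $f$ also holds for $g$.
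\end{convention}

Suppose $g$ has the combinatorics of $f$. The image of an interval between two marked points is spanned by the images of its endpoints and of the critical points in it, so it is determined by the order of the marked points. Thus \textbf{b} holds for $g$, and \textbf{c} holds for those intervals in $N$ whose endpoints are distinct marked points.

\begin{remark}
The conjecture is often stated for ``independent'' critical points. If the critical points in $T$ have infinite and pairwise disjoint orbits, then (ii) follows from (i). Indeed, each endpoint of $T$ is post-critical, hence neither critical nor preperiodic, and so an iterate of $f$ maps a neighborhood of $T$ into $T$. Theorem \ref{main} allows critical relations as long as (ii) holds. Condition (iii) is automatic for a map in $\mathcal{P}$ with both critical points in $T$.
\end{remark}

\section{Constructing Broken Tangencies and Barrier Curves}\label{construction}
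This section contains the two constructions on which the theorem rests. Proposition \ref{saddle-node} reduces the direction of a bifurcation to a sign attached to a homoclinic tangency. Proposition \ref{bitransitive} produces both signs near a bitransitive homoclinic orbit. Proposition \ref{barrier} shows what would follow if only one sign occurred.

A \textit{homoclinic orbit} of $g\in\mathcal{U}$ is a sequence $(x_j)_{j\in\mathbb{Z}}$ in $N$ with $g(x_j)=x_{j+1}$, which lies in $O_g$ for large $j$ and tends to $O_g$ as $j\to-\infty$. It passes through each critical point at most once, since a critical point on it is not periodic. We call it a \textit{tangency} if it contains exactly one critical point, and \textit{bitransitive} if it contains at least two. The part preceding its first critical point can be continued to all nearby maps, by following finitely many regular inverse branches into $J$ and then iterating $h_g$.

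Consider a tangency with critical point $x_0=c$, and choose $b\geq1$ with $x_b$ the continuation of $p$. For $\tilde g$ near $g$, let $z(\tilde g)$ be the point near $x_1$ which $\tilde g^{\,b-1}$ sends to the continuation of $p$. Denoting continued critical points by the same letters, set
$$\Delta(\tilde g):=\tilde g(c)-z(\tilde g).$$
The tangency persists exactly when $\Delta=0$. Differentiation at $g$ in a direction $u$ gives the usual transversality sum (compare \cite{Tsu}), and we attach a sign to it:
\begin{equation}\label{sigma}
d\Delta(u)=\sum_{j\geq0}\frac{u(x_j)}{Dg^j(x_1)},\qquad \sigma(u):=-g''(c)\,d\Delta(u).
\end{equation}
Following the terminology of \cite{KKY}, we say that $u$ \textit{makes} the tangency if $\sigma(u)>0$, and \textit{breaks} it if $\sigma(u)<0$. The next statement is a standard one, which we prove for completeness.

\begin{proposition}\label{saddle-node}
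Let $\{g_t\}$ be a family and $t_*\in(0,1)$. Suppose that $g_{t_*}\in\mathcal{U}$ has a tangency which is made (respectively broken) by $u=\partial_tg_t|_{t=t_*}$. Then every neighborhood of $t_*$ contains an orbit-creating (respectively orbit-annihilating) parameter whose bifurcating cycle lies in $N$.
\end{proposition}

\begin{proof}
Choose $a\geq1$ with $x_{-a}\in\inte J$. For $t$ near $t_*$, let $B_t$ be the inverse branch of $g_t^a$ from a neighborhood of $c$ to one of $x_{-a}$. Let $A_t$ be the inverse branch of $g_t^{b-1}$ from a neighborhood of $x_b$ to one of $x_1$. For large $k$,
\begin{equation}\label{branch}
\psi_{k,t}:=A_t\circ h_{g_t}^k\circ B_t
\end{equation}
is an inverse branch of $g_t^{n-1}$, where $n=a+k\ell+b$, and it is defined on a fixed neighborhood of $c$. The iterates of the contractions $h_{g_t}$ converge to their fixed point in the $C^2$ topology, jointly in $(t,x)$. Therefore
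$$\Phi_k(t,x):=g_t(x)-\psi_{k,t}(x)\ \longrightarrow\ \Phi(t,x):=g_t(x)-z(g_t)$$
in $C^2$ near $(t_*,c)$. At this point $\Phi=\partial_x\Phi=0$ and $\partial_t\Phi\cdot\partial_x^2\Phi=-\sigma(u)\neq0$, so it is a non-degenerate zero of $(\Phi,\partial_x\Phi)$. Hence $(\Phi_k,\partial_x\Phi_k)$ has a zero $(t_k,y_k)\to(t_*,c)$, at which $\partial_t\Phi_k\cdot\partial_x^2\Phi_k$ has the sign of $-\sigma(u)$.

Near $(t_k,y_k)$ we have
$$g_t^n(x)-x=g_t^{n-1}(g_t(x))-g_t^{n-1}(\psi_{k,t}(x))=D(t,x)\,\Phi_k(t,x)$$
with $D$ a non-vanishing $C^2$ function. So $y_k$ is a fixed point of $g_{t_k}^n$ of multiplier $1$, and \eqref{fold} has the sign of $-\sigma(u)$. The orbit of $y_k$ comes close to $c$ only once in $n$ steps, so $n$ is its exact period. It lies in $N$ because $N$ is forward invariant.
\end{proof}

The reversal of sign in the next proposition is the mechanism described in \cite{DGYKK,DGK}. An orbit can pass a second critical point on either side, and the two sides have opposite orientations.

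\begin{proposition}\label{bitransitive}
Suppose that $g\in\mathcal{U}$ has a bitransitive homoclinic orbit, or two tangencies with different critical points. Then for every $v\in E$ there are pairs $(\tilde g,\tilde v)\in\mathcal{U}\times E$ arbitrarily close to $(g,v)$ such that $\tilde v$ breaks a tangency of $\tilde g$.
\end{proposition}

\begin{proof}
We extend the definition of $\Delta$. Let $c_1,\dots,c_k$ be distinct critical points in $N$ that are eventually mapped to $O_g$, and suppose that their forward orbits contain no other critical point. Let $e_i=g^{n_i}(c_i)$, with $n_i\geq1$ minimal, be critical or in $O_g$. Let $z_i(\tilde g)$ be the point near $g(c_i)$ which $\tilde g^{\,n_i-1}$ sends to the continuation of $e_i$, and put
\begin{equation}\label{connections}
\Delta_i(\tilde g):=\tilde g(c_i)-z_i(\tilde g).
\end{equation}
By Lemma \ref{independent} below, $\Delta_1,\dots,\Delta_k$ are local coordinates on a suitable $k$-dimensional affine slice through $g$.

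\emph{From two tangencies to a bitransitive orbit.} Let $c_1,c_2$ be the critical points of the two tangencies. Form the inverse branch \eqref{branch}, with $m$ iterates of the contraction, taking $B$ from the backward half of the second tangency and $A$ from the forward half of the first. Its value at $c_2$ is a preimage $z_{1,m}(\tilde g)$ of $c_2$, and $z_{1,m}\to z_1$ in $C^1$ on the slice. So the equations
$$\tilde g(c_1)=z_{1,m}(\tilde g),\qquad\Delta_2(\tilde g)=0$$
have solutions that tend to $g$ as $m\to\infty$. Each has a homoclinic orbit through $c_1$ and then $c_2$. It therefore suffices to treat the bitransitive case.

\emph{Removing a critical point from the orbit.} Let $c_1,\dots,c_k$, with $k\geq2$, be the critical points of a homoclinic orbit in the order in which they occur. Write $n=n_1$ and set
$$y(\tilde g):=\tilde g^{\,n}(c_1)-c_2,\qquad H(\tilde g):=\tilde g^{\,n+1}(c_1)-z_2(\tilde g).$$
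At $g$ we have $dy=Dg^{n-1}(g(c_1))\,d\Delta_1$, with a non-zero factor. Since $c_2$ is critical, $H=\Delta_2+O(y^2)$, and so $dH=d\Delta_2$ at $g$. Thus $y,H,\Delta_3,\dots,\Delta_k$ are also coordinates on the slice. Let $g_\epsilon$ be the map with $y=\epsilon$ and all other coordinates zero. For small $\epsilon\neq0$ the orbit of $c_1$ misses $c_2$, lands on $z_2$ one step later, and then continues as before. So $g_\epsilon$ has a homoclinic orbit with $k-1$ critical points. Repeating this step, we may assume that $k=2$.

\emph{The change of sign.} Choose $\tilde v$ close to $v$ with $d\Delta_2(\tilde v)\neq0$ at $g$. For small $\epsilon\neq0$ the map $g_\epsilon$ has a tangency at $c_1$. The point $z$ belonging to this tangency satisfies $\tilde g^{\,n}(z)=z_2$. Hence at $g_\epsilon$
$$dH(\tilde v)=Dg_\epsilon^{n-1}(g_\epsilon(c_1))\cdot g_\epsilon'(c_2+\epsilon)\cdot d\Delta(\tilde v).$$
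As $\epsilon\to0$, the left side and the first factor on the right have non-zero limits. The second factor changes sign with $\epsilon$. Therefore $d\Delta(\tilde v)$ changes sign with $\epsilon$, and for one of the two signs $\tilde v$ breaks the tangency.
\end{proof}

\begin{lemma}\label{independent}
The differentials at $g$ of the functions \eqref{connections} are linearly independent on $E$. In particular, the form $\sigma$ of a tangency is not zero on $E$.
\end{lemma}

\begin{proof}
The forward orbits of $c_1,\dots,c_k$ form a finite set. In the smooth case, let $u_i$ equal $1$ near $c_i$ and $0$ near all other points of this set. Adding a small multiple of $u_i$ to $g$ moves none of the points $c_j$, $e_j$, $z_j$. Hence $d\Delta_j(u_i)$ is $1$ for $j=i$ and $0$ otherwise.

In the cubic case we only use attractors containing both critical points. The cycles in $\partial I$ are then repelling, so $\mathcal{P}$ is transverse to the affine conjugacy classes. Let $j\geq k$ be the number of critical points with finite orbits. By the transversality theorem of Levin, Shen and van Strien \cite[Theorem 3.2 and its polynomial version]{LSvS}, the directions along which all critical relations of $g$ persist to first order form a subspace of codimension at least $j$. Each of the $j$ critical points gives one linear form, whose vanishing says that its first landing on a critical point or on a repelling cycle persists to first order. The common kernel of these $j$ forms lies in that subspace, so the forms are independent. The $d\Delta_i$ are among them.
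\end{proof}

We come to the barriers. A possibly degenerate interval in $N$ will be called \textit{free} for $g$ if none of its iterates has a point of $O_g$ in its interior.

\begin{proposition}\label{barrier}
Let $\mathcal{V}\subset\mathcal{U}$ be open, and let $v\in E$ and $\eta>0$. Assume that
\begin{equation}\label{hypothesis}
\text{no $u\in E$ with $\|u-v\|\leq\eta$ breaks a tangency of a map in $\mathcal{V}$.}
\end{equation}
Let $g_0$ have the combinatorics of $f$, let $0\neq w\in E$, and put $\delta=\|w\|/\eta$. Suppose that the maps
$$g_{s,\tau}:=g_0+sw+\tau v,\qquad(s,\tau)\in[0,1]\times[-4\delta,4\delta],$$
lie in $\mathcal{V}$. Then $g_0+w+\tau v$ has the combinatorics of $f$ for some $\tau\in[-\delta,\delta]$.
\end{proposition}

\begin{proof}
\emph{A slope bound.} Suppose that a critical point $c\in N$ of some $g\in\mathcal{V}$ is eventually mapped to $O_g$. By Proposition \ref{attractor}\textbf{d}, it lies on a homoclinic orbit. By \eqref{hypothesis} and Proposition \ref{bitransitive}, this orbit is a tangency, and no other critical point in $N$ is eventually mapped to $O_g$. The non-zero linear form $\sigma$ is non-negative on the ball of radius $\eta$ about $v$. It follows that
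\begin{equation}\label{slope}
\sigma(v)>0,\qquad|\sigma(w)|\leq\delta\,\sigma(v).
\end{equation}

\emph{The barriers.} Let $Z_n$ be the compact set of those $(s,\tau)$ in the rectangle for which $g_{s,\tau}^n$ sends some critical point in $N$ to the continuation of $O$. Then $Z_n\subset Z_{n+1}$. By the previous paragraph, near each of its points $Z_n$ is given by a single equation $\Delta=0$, and so is $Z_m$ for each $m\geq n$, with the same $\Delta$. By \eqref{slope}, $Z_n$ is locally the graph of a function $\tau=\beta(s)$ with $|\beta'|\leq\delta$.

Call a component of some $Z_n$ a \textit{barrier} if it meets $\{|\tau|\leq2\delta\}$. The slope bound keeps a barrier away from the top and bottom of the rectangle, so it is a graph over all of $[0,1]$. Two barriers are equal or disjoint, and each $Z_n$ contains finitely many. None passes through $(0,0)$, because $g_0$ has the combinatorics of $f$.

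Let $\alpha_n^-$ be the pointwise maximum of $-2\delta$ and the barriers $\beta$ in $Z_n$ with $\beta(0)<0$. Let $\alpha_n^+$ be the pointwise minimum of $2\delta$ and those with $\beta(0)>0$. Barriers of the first kind satisfy $\beta(s)<\delta s$, and those of the second kind satisfy $\beta(s)>-\delta s$. Hence $\alpha_m^-<\alpha_n^+$ for all $m,n$. The region
$$\Sigma_n:=\left\{(s,\tau)\mid\alpha_n^-(s)<\tau<\alpha_n^+(s)\right\}$$
is connected, contains $(0,0)$, and is disjoint from $Z_n$. The function
$$\tau(s):=\max\left\{-\delta s,\ \sup_n\alpha_n^-(s)\right\}$$
is $\delta$-Lipschitz and vanishes at $0$. Its graph lies in the closure of every $\Sigma_n$. We shall show that each map $g_s:=g_{s,\tau(s)}$ has the combinatorics of $f$.

\emph{The combinatorics between the barriers.} Fix two marked points $a,b$ in the same component of $N$, and an integer $m\geq0$. For a map $g$ in the rectangle, let
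$$Q_m(g):=O_g\cap g^m([a,b]),$$
regarded as a subset of $O$. We claim that $Q_m$ is constant on $\Sigma_n$ for large $n$. Non-membership in $Q_m$ is an open condition. Suppose now that $q\in Q_m(g)$ at a point of $\Sigma_n$. If $q$ is the image of $a$ or $b$, then, $n$ being large, that marked point is one of the labeled points of $O_g$, and $q$ remains in $Q_m$ for nearby maps. Otherwise, since $q$ is not a critical value of $g^m|_N$, it is interior to $g^m([a,b])$, and again it remains in $Q_m$. This proves the claim.

Passing to the closure of $\Sigma_n$, we obtain for all $s$ and $m$
\begin{equation}\label{squeeze}
O_{g_s}\cap\inte g_s^m([a,b])\ \subset\ Q_m(g_0)\ \subset\ Q_m(g_s).
\end{equation}
Suppose $a\neq b$ for $g_0$. Then some $Q_m(g_0)$ has three elements, so for $g_s$ the interval $[a,b]$ is neither degenerate nor free. By continuity in $s$, all strict inequalities between marked points persist. No critical point of $g_0$ in $N$ is periodic, so this also shows that no interval $[c,g_s^k(c)]$ with $c\in N$ critical and $k\geq1$ is free. By Lemma \ref{free} below, $g_s$ has no non-degenerate free interval.

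Suppose finally that $a=b$ for $g_0$, with different labels. This point is never mapped to $O_{g_0}$, so every $Q_m(g_0)$ is empty. By \eqref{squeeze}, $[a,b]$ is free for $g_s$, and hence $a=b$ for $g_s$. Thus $g_s$ has the combinatorics of $f$, and we take $\tau=\tau(1)$.
\end{proof}

It remains to exclude free intervals. Uniform control of attracting cycles near a given map was obtained by Kozlovski \cite{Koz}. We need neutral cycles as well, and give a direct argument.

\begin{lemma}\label{free}
The following holds for all $g$ sufficiently $C^3$-close to $f$. Suppose that no interval $[c,g^k(c)]$, with $c\in N$ critical and $k\geq1$, is free. Then all cycles of $g$ in $N$ are repelling, and $g$ has no non-degenerate free interval.
\end{lemma}

\begin{proof}
Let $U$ be as in Lemma \ref{schwarzian} below. Choose an open neighborhood $U'$ of the critical points in $N$ with $\overline{U'}\subset U$, and a positive $\epsilon$ smaller than the distance from $U'$ to the complement of $U$. Apply Proposition \ref{attractor}\textbf{c} to finitely many short intervals covering $N$. This shows that, for $g$ near $f$, free intervals are shorter than $\epsilon$. By \textbf{F2} we may also assume that every non-repelling cycle of $g$ in $N$ meets $U'$.

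Subintervals, images and closures of free intervals are free. So is the union of two free intervals with non-degenerate intersection. Hence every non-degenerate free interval lies in a unique maximal one, which is closed. Moreover, an interval in $N$ with a free iterate is free, because $O_g$ contains no critical point.

\emph{There is no non-degenerate free interval $K$ with $g^n(K)\subset K$.} Suppose that there is one, and take it maximal. By hypothesis no iterate of $K$ contains a critical point. So $R:=g^{2n}$ has positive derivative on $K$, and it has a fixed point in $K$ with $R'\leq1$. The cycle of this point meets $U'$. Replacing $K$ with the maximal free interval containing a suitable iterate, we may assume that $K$ meets $U'$, so that $K\subset U$.

If an endpoint of $K$ were mapped by $R$ into $\inte K$, or were a fixed point with $R'<1$, a slightly larger interval would be free. So both endpoints are fixed with multiplier at least $1$. The same holds for the endpoints of $g(K)$, on which $SR<0$ by Lemma \ref{schwarzian}. By \textbf{F4}, $R'>1$ in the interior of $g(K)$. This is impossible, since $R$ maps $g(K)$ onto itself.

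\emph{All cycles in $N$ are repelling.} An attracting cycle would give an interval of the kind just excluded. A neutral cycle of period $n$ meets $U'$, so at one of its points $R=g^{2n}$ has $R'=1$ and $SR<0$. Then $R''\neq0$ or $R'''<0$ there. In both cases the point attracts an adjacent interval, which is again of the excluded kind.

\emph{There is no non-degenerate free interval.} By \textbf{F1}, infinitely many iterates of such an interval would have a critical point in their interiors. Two of them would therefore overlap. The maximal free interval containing the earlier one would then be mapped into itself by an iterate of $g$.
\end{proof}

The next lemma makes \textbf{F3} uniform. The use of a change of coordinates to improve a Schwarzian estimate is in the spirit of \cite{GSS}.

\begin{lemma}\label{schwarzian}
There is an open neighborhood $U\subset N$ of the critical points of $f$ in $N$ such that the following holds for all $g$ sufficiently $C^3$-close to $f$. If $x\in N$, $g^n(x)\in U$ and $Dg^{n+1}(x)\neq0$, then $Sg^{n+1}(x)<0$.
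\end{lemma}

\begin{proof}
Apply \textbf{F3} both to $f$ and to its conjugate by $x\mapsto\tan x$, whose Schwarzian derivative is $2$. We obtain $U$ such that
\begin{equation}\label{two inequalities}
Sf^{n+1}(x)<0\qquad\text{and}\qquad Sf^{n+1}(x)+2\left(Df^{n+1}(x)\right)^2<2
\end{equation}
whenever $f^n(x)\in\overline U$ and $Df^{n+1}(x)\neq0$.

By the composition rule it suffices to treat the case where $n$ is the first time at which the orbit of $x$ is in $U$. Writing $y_i=g^{n-i}(x)$, we have
\begin{equation}\label{sum}
\frac{Sg^{n+1}(x)}{(Dg^n(x))^2}=\sum_{i=0}^n\frac{Sg(y_i)}{(Dg^i(y_i))^2}.
\end{equation}
By \textbf{F2}, the terms with $i\geq1$ are $O(\lambda^{-2i})$, uniformly for $g$ near $f$.

Suppose that \eqref{sum} is non-negative for orbit segments of a sequence of maps tending to $f$. The term $Sg(y_0)$ tends to $-\infty$ if $y_0$ tends to a critical point, so $y_0$ stays away from the critical points. Along a subsequence the segments converge to a finite or infinite backward orbit $y_0,y_1,\dots$ of $f$. Here $y_0\in\overline U$ is not critical, and the corresponding sum is non-negative. If this orbit is finite, we contradict the first inequality in \eqref{two inequalities}. If it is infinite, apply the second inequality at $x=y_n$, divide by $(Df^n(y_n))^2$, and let $n\to\infty$. The sum is then at most $-2f'(y_0)^2<0$, again a contradiction.
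\end{proof}

\section{Proof of the Main Theorem}\label{proof}
Proposition \ref{barrier} says that, in the absence of broken tangencies, any small perturbation can be compensated by moving in the single direction $v$. With two critical points in the attractor, one direction is not enough.

\begin{proof}[Proof of Theorem \ref{main}]
Let $f\in\mathcal{X}$ have a chaotic attractor $T$ containing at least two critical points, and keep Convention \ref{marked}. We first prove:
\begin{enumerate}
\item[$(*)$] \textit{For every $v\in E$ there are pairs $(g,u)$ arbitrarily close to $(f,v)$ such that $u$ breaks a tangency of $g$.}
\end{enumerate}
Suppose not. Then \eqref{hypothesis} holds for some neighborhood $\mathcal{V}$ of $f$ and some $\eta>0$. After halving $\eta$ we may replace $v$ with any sufficiently close element of $E$.

\emph{The cubic case.} The space $E$ is a plane, so we may pick a small $w\in E$ which is not a multiple of $v$. Proposition \ref{barrier} gives a map $f+w+\tau v\neq f$ with the combinatorics of $f$. By Lemma \ref{conjugacy} below it is conjugate to $f$, and both maps have only repelling cycles. This contradicts Theorem \ref{rigidity}.

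\emph{The smooth case.} We may assume that $v$ is a non-zero polynomial which vanishes at the endpoints of $\tilde I:=[-3,4]$. Lemma \ref{extension} below provides a map $\tilde f:\tilde I\to\tilde I$ that agrees with $f$ on $N$ and has simple dynamics elsewhere. A map $G$ near $\tilde f$ agrees on $N$ with $f+(G-\tilde f)|_I\in\mathcal{V}$. The marked points depend only on the restriction to $N$, so Proposition \ref{barrier} applies to such maps $G$.

Choose a polynomial $P$ that fixes the endpoints of $\tilde I$ and is close to $\tilde f$. Proposition \ref{barrier}, with $w=P-\tilde f$, gives a polynomial $G_0=P+\tau v$ with the combinatorics of $f$. Since $|\tau|\leq\|w\|/\eta$, it is as close to $\tilde f$ as we wish. By Lemma \ref{conjugacy}, $G_0$ satisfies the hypotheses of Theorem \ref{manifold} for small $a$, and its critical points in $N$ are not in basins of periodic attractors. Its conjugacy class $\mathcal{T}\subset\mathcal{B}_a^\nu$ therefore has codimension at least two.

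Polynomials vanishing on $\partial\tilde I$ are dense in the tangent space of $\mathcal{B}_a^\nu$. So there is a finite-dimensional space $E_0$ of such polynomials which contains $v$ and is transverse to $\mathcal{T}$ at $G_0$. Near the origin,
$$M:=\left\{u\in E_0\mid G_0+u\in\mathcal{T}\right\}$$
is a submanifold of $E_0$ of codimension at least two. The image of this part of $M$ in $E_0/\mathbb{R}v$ has measure zero.

On the other hand, apply Proposition \ref{barrier} at $G_0$. For every small $w\in E_0$ there is $\tau$ with $|\tau|\leq\|w\|/\eta$ such that $G_0+w+\tau v$ has the combinatorics of $f$. By Lemma \ref{conjugacy}, $w+\tau v\in M$. So the image of $M$ contains a neighborhood of the origin. This contradiction proves $(*)$.

\emph{From maps to families.} Let $\Lambda\subset(0,1)$ be an open interval and $V$ a finite union of open intervals, all with rational endpoints. Let $\mathcal{G}^+(\Lambda,V)$ be the set of families with an orbit-creating parameter in $\Lambda$ whose bifurcating cycle lies in $V$. Define $\mathcal{G}^-(\Lambda,V)$ in the same way with orbit-annihilating parameters. These sets are open by the implicit function theorem, so their boundaries are nowhere dense. Let $\mathcal{R}$ be the complement of the union of these countably many boundaries. It is residual.

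Let $\{f_t\}$ be any family such that $f:=f_{t_0}$, with $t_0\in\Lambda$, has a chaotic attractor $T\subset V$ containing at least two critical points. Take $N\subset V$. We claim that $\{f_t\}$ is in the closure of both $\mathcal{G}^\pm(\Lambda,V)$.

We may assume that $v:=\partial_tf_t|_{t=t_0}$ belongs to $E$. This is an issue only in the smooth case with $r<\infty$. There we approximate $\{f_t\}$ by a $C^\infty$ family $\{P_t\}$ and replace it with $\{P_t+f-P_{t_0}\}$. Now take $(g,u)$ from $(*)$. The family
$$g_t:=f_t+(g-f)+(t-t_0)(u-v)$$
is close to $\{f_t\}$, and passes through $g$ with velocity $u$ at $t_0$. By Proposition \ref{saddle-node} it lies in $\mathcal{G}^-(\Lambda,V)$. Applying $(*)$ to $-v$ gives pairs $(g,u)$ near $(f,v)$ for which $u$ makes a tangency, and hence nearby families in $\mathcal{G}^+(\Lambda,V)$. This proves the claim.

If in addition $\{f_t\}\in\mathcal{R}$, it therefore belongs to both $\mathcal{G}^\pm(\Lambda,V)$, for all $\Lambda\ni t_0$ and all $V\supset T$. When $V$ is small, every cycle of $f_{t_0}$ in $V$ is repelling, so the bifurcation parameters obtained differ from $t_0$. Shrinking $\Lambda$ gives infinitely many of each kind.
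\end{proof}

Two lemmas were used above. They turn equality of combinatorics in $N$ into a conjugacy on a whole interval.

\begin{lemma}\label{extension}
In the smooth case, put $B^-=[-2,-1]$, $B^+=[2,3]$ and $W=B^-\cup N\cup B^+$. There is a $C^r$ map $\tilde f:\tilde I\to\tilde I$ with non-degenerate critical points, which fixes both endpoints and agrees with $f$ on $N$, such that:
\begin{enumerate}
\item $\tilde f(B^\pm)\subset\inte B^\pm$, and $0<\tilde f'<1$ on $B^\pm$;
\item the critical points outside $N$ have their values in $\inte(B^-\cup B^+)$, and these values and the endpoints of $B^\pm$ have infinite, pairwise disjoint orbits;
\item $|\tilde f'(x)|>2$ whenever $\tilde f(x)\notin\inte W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde f$ be an increasing affine contraction on each of $B^\pm$, as in (1). In each gap between consecutive components of $W$ insert one or two turning points, as required by the signs of the derivative at the two ends of the gap. Give the maxima values in $\inte B^+$ and the minima values in $\inte B^-$. On $[-3,-2]$ and $[3,4]$ let $\tilde f$ be increasing. The values at the points of $\partial W$ and at the new turning points all lie in $\inte W$. We may therefore make each lap steep wherever its values are outside $\inte W$, and use up the remaining length of the lap where its values are inside. This gives (3). A generic choice of the new critical values gives (2).
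\end{proof}

\begin{lemma}\label{conjugacy}
In the cubic case put $\tilde f=f$ and $\tilde I=I$, and let $G\in\mathcal{P}$. In the smooth case let $G$ be a $C^r$ map that fixes the endpoints of $\tilde I$. Suppose that $G$ is sufficiently close to $\tilde f$ and has the combinatorics of $f$. Then $G$ is conjugate to $\tilde f$ by an increasing homeomorphism of $\tilde I$ respecting the critical points. All cycles of $G$ are repelling, except in the smooth case for two hyperbolic attracting fixed points in $B^\pm$.
\end{lemma}

\begin{proof}
By the observation following Convention \ref{marked}, $G$ satisfies the hypothesis of Lemma \ref{free}. So its cycles in $N$ are repelling, and the iterated preimages of $O_G$ are dense in $N$.

Let $X_G$ consist of $\partial\tilde I$, the marked points and, in the smooth case, $B^-\cup B^+$. This set is forward invariant and contains all critical values. We check the assertion about cycles, and that $\bigcup_kG^{-k}(X_G)$ is dense in $\tilde I$.

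In the cubic case, a non-repelling cycle would attract a critical point by Fatou's theorem. This is impossible, as both critical orbits stay in $N$. By \textbf{F1}, every interval then has an iterate that meets $\inte N$.

In the smooth case, properties (1) and (3) of Lemma \ref{extension} pass to $G$. Hence every cycle outside $W$ is repelling, and every interval has an iterate that meets $\inte W$. Density follows in both cases, and the same argument applies to $\tilde f$.

Matching the marked points gives an increasing bijection between those of $\tilde f$ and those of $G$. In the smooth case, extend it by increasing conjugacies on $B^\pm$ that match the critical values lying there. These exist by (2), because a conjugacy between increasing contractions can be prescribed freely on a fundamental domain on each side of the fixed point. We obtain an increasing bijection $\theta_0:X_{\tilde f}\to X_G$. It conjugates the dynamics, matches the critical values, and sends the points in each lap of $\tilde f$ to the corresponding lap of $G$.

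We finish with the usual pullback argument. Define $\theta_{k+1}$ lap by lap through $G\circ\theta_{k+1}=\theta_k\circ\tilde f$. This gives increasing bijections $\theta_k:\tilde f^{-k}(X_{\tilde f})\to G^{-k}(X_G)$, each extending the previous one. Their union is an increasing bijection between dense subsets of $\tilde I$. It extends to a homeomorphism, which is the required conjugacy.
\end{proof}

\begin{thebibliography}{DGYKK92}

\bibitem[BvS13]{BvS15x}\label{bvs13}
\vspace{-\baselineskip}
\end{thebibliography}
\end{document}
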